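\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Renormalons and the Borel plane of Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

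\begin{abstract}
We locate the possible singularities of the Borel transform of
four-dimensional Yang--Mills perturbation theory. For the gauge group
$SU(N)$ we consider the renormalized correlation functions of local
operators, summed over all Feynman graphs. Their Borel transforms
continue analytically along every path of length less than $c_0N$ that
avoids the integers, where $c_0>0$ is an absolute constant. The integers
are the positions of the renormalons predicted by 't~Hooft and Parisi,
and $N$ is the order of the distance to the first predicted instanton
singularity. Every term of the $1/N$ expansion is resurgent, with
singularities only over the integers. The proof turns the independence
of the counterterms from the unit of mass into a nonlinear difference
equation for Wilson's effective interaction. The Stokes phenomenon,
which is absent from the Riemann--Hilbert correspondence of Connes and
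Marcolli, thus becomes well defined for the large $N$ theory.
\end{abstract}

\maketitle

\section{Introduction}

The perturbation series of a renormalized quantum field theory is
expected to diverge, in a way that is recorded by the singularities of
its Borel transform. The purpose of this paper is to prove a theorem on
the position of these singularities for Yang--Mills theory in four
dimensions.

Connes and Marcolli \cite{CM} classified counterterms, through a
Riemann--Hilbert correspondence, by the representations of a universal
group $U^*$. Their physical input is that the counterterms do not depend
on the unit of mass. They compared $U^*$ with the wild fundamental group
of differential Galois theory, and observed that it resembles only the
exponential torus of that group. The Stokes phenomenon is invisible as
long as one works order by order.

To see it, one has to continue the Borel transform of the whole series.
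The expected answer goes back to 't~Hooft \cite{tH1} and Parisi
\cite{Par}. For the group $SU(N)$, in the natural normalization of the
Borel variable, there should be ultraviolet renormalons at negative
integers, infrared renormalons at positive integers, and
instanton--anti-instanton singularities at positive multiples of $11N/3$.
This picture underlies the treatment of power corrections in QCD
\cite{Ben}. It rests on special families of graphs and on a heuristic use
of the operator product expansion. The absence of other singularities is
a real issue: unexpected ones were found for the free energy of
two-dimensional integrable models in an external field \cite{MMR}.

The classical rigorous results concern the neighborhood of the origin.
Convergence of the Borel transform was proved for $\phi^4_4$ by de
Calan and Rivasseau \cite{dCR} (see also \cite{DFR}, \cite{Kop}), and for
QED in \cite{FHRW}. Massive planar models were summed by 't~Hooft
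\cite{tH2} and Rivasseau \cite{Riv}. For Yang--Mills theory, bounds at
every fixed order are given in \cite{FHH}. Continuation past the
renormalons has been studied for truncated Schwinger--Dyson equations
\cite{BC}, \cite{Cl}. We know of no published proof of such a
continuation for the full series of four-dimensional Yang--Mills theory.

We prove that, up to a distance proportional to $N$, the Borel transform
has no singularities outside the integers, on any sheet. Each term of
the $1/N$ expansion continues indefinitely, and is therefore resurgent
in the sense of \'Ecalle \cite{Ec}. The precise statement is Theorem
\ref{main}. It applies to the elementary fields and to composite
operators, including gauge invariant ones.

The proof starts from the same input as \cite{CM}. We use it to show that
Wilson's effective interaction, as a formal series in the coupling,
solves a difference equation in a Banach space. The left side of the
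equation is the flow of the coupling, and the right side is one step of
Wilson's transformation \cite{WK}. The description of a renormalized
trajectory as a formal invariant curve was used for $\phi^4_4$ by
Wieczerkowski \cite{Wie}. Gauge invariance enters only through the
existence of this formal solution, which dimensional regularization
provides. We never have to restore the Slavnov--Taylor identities in the
presence of a cutoff.

Two properties of the equation then govern the Borel plane. First, the
spectrum of its linearization at the classical theory is given by the
dimensions of local operators, and this produces the integers. Second,
the $\ell$-loop part of one step is bounded by
$C^{\ell+1}(1+\ell/N)^\ell$, like a moment of a Gaussian matrix, and this
produces the length $c_0N$. We solve the equation in a Banach algebra of
analytically continuable germs, constructed with the contour
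deformations of Sauzin \cite{Sau1} and Kamimoto \cite{Kam}.

The theorem says where singularities can occur. We do not prove that a
given integer is singular, and we do not compute $c_0$. For small $N$
the theorem may therefore give only a neighborhood of the origin.

\section{Correlation functions in minimal subtraction}

Let $\Phi=(A,c,\bar c)$ denote the gauge field and the ghosts on
Euclidean $\R^4$, with values in traceless $N\times N$ matrices. We put
$\tr=N^{-1}\Tr$ and $\nu=N^{-2}$. We work in the Landau gauge, with the
action
\[
N^2\int \tr\Big(\tfrac14F_{\alpha\beta}F_{\alpha\beta}
+\partial_\alpha\bar c\,(\partial_\alpha c-i\sqrt a\,[A_\alpha,c])\Big),
\]
where $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha
-i\sqrt a\,[A_\alpha,A_\beta]$ and $a$ is the 't~Hooft coupling. We use
dimensional regularization and minimal subtraction, with unit of mass
$\mu$. In terms of $t=\log\mu^2$, the coupling flows by
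$da/dt=-b_0a^2-b_1a^3-\cdots$. Here $b_0>0$ and $b_1/b_0^2=102/121$ do
not depend on $N$.

Following 't~Hooft, we replace $a$ by the unique formal series
$x=(b_0a)^{-1}+O(a)$ such that
\begin{equation}\label{flow}
\frac{dx}{dt}=1+\frac{102}{121\,x}.
\end{equation}
In the usual notation $1/x=11N\alpha_s/12\pi+O(\alpha_s^3)$. The Borel
transform of $f=\sum_{n\geq0}f_nx^{-n}$ is
\[
\hat f(u)=\sum_{n\geq1}f_n\frac{u^{n-1}}{(n-1)!}.
\]

We substitute $(xz)^{1/2}\Phi$ for $\Phi$. Here $z=(z_A,z_c)$ is a pair of
series $1+O(1/x)$, one for the gauge field and one for the ghosts, to be
fixed later. The action, with its counterterms, takes the form
\begin{equation}\label{action}
x\big(\tfrac12\langle\Phi,K\Phi\rangle-I(\Phi)\big),
\end{equation}
where $I$ is a power series in $1/x$. The symbol of $K$ is
$p^2\delta_{\alpha\beta}-p_\alpha p_\beta$ on the gauge field and $p^2$ on
the ghosts. We write $\Pi=K/p^2$. As infrared regularization we cut off
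the Schwinger parameters at $T$, that is, we use the propagator $C_T/x$
with
\[
C_T=K\int_0^T\alpha\,e^{-\alpha p^2}d\alpha
=\big(1-\chi(Tp^2)\big)\frac{K}{p^4},\qquad \chi(s)=(1+s)e^{-s}.
\]

Color factors are computed by contracting two fields $X$ according to
\begin{equation}\label{color}
\begin{aligned}
\tr(XB)\tr(XB')&\mapsto\nu\,\big(\tr(BB')-\tr B\,\tr B'\big),\\
\tr(XBXB')&\mapsto\tr B\,\tr B'-\nu\tr(BB').
\end{aligned}
\end{equation}
The result is a combination of products of traces of length at least
two, with coefficients polynomial in $\nu$. These products are linearly
independent for large $N$. We treat them as independent symbols, so that
identities valid for all $N$ hold over $\C[\nu]$.

A \emph{monomial} is a product of traces of fields and their derivatives
at one point. Its dimension is the number of fields plus the number of
derivatives. We allow it to contain a constant traceless matrix $\theta$,
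so that the monomials $\tr(\theta\Phi)$ represent the elementary fields.

We take from renormalization theory the following standard facts
(\cite{tHV}, \cite{BM}, \cite{Col}).
\begin{itemize}
\item[(A)] The counterterms are local, and depend neither on $\mu$ nor on
the infrared regularization. Those of a monomial are combinations of
monomials of the same dimension. With these counterterms, amplitudes with
insertions at distinct points have no pole at $D=4$. Lines whose
propagators have Gaussian decay in $p$ need no further subtraction, and
can be integrated in four dimensions after passing to the limit.
\item[(B)] The counterterms of the action amount to a rescaling of the
coupling and of the fields. A change of $\mu$ is therefore compensated by
the flow \eqref{flow}, a rescaling of the fields, and a linear
transformation of the renormalized monomials of each dimension. The last
two are given by series $1+O(1/x)$.
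\end{itemize}

\begin{Def}
A \emph{closed family} of dimension $\Delta\geq1$ is a finite list of
combinations, over $\C[\nu][[1/x]]$, of renormalized monomials of
dimension $\Delta$. We require that its span be stable under the
transformations in {\rm(B)}, and that its terms of order $x^0$ be linearly
independent and not depend on $\nu$. A \emph{finite renormalization} of
the family is a change of basis by a matrix $1+O(1/x)$.
\end{Def}

The gauge field and the ghosts form closed families, and so does a basis
of the monomials of a given dimension. Take operators
$\cO_1,\dots,\cO_n$ from closed families and distinct points
$y_1,\dots,y_n\in\R^4$. The correlation function
\begin{equation}\label{corr}
G(x)=\langle\cO_1(y_1)\cdots\cO_n(y_n)\rangle=\sum_{m\geq0}G_mx^{-m}
\end{equation}
is the coefficientwise limit, as $T\to\infty$, of the sum of all
renormalized graphs without vacuum components. The existence of this
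limit will also come out of the proof. Each $G_m$ is a polynomial in
$\nu$, and $G=\sum_h\nu^hG^{(h)}$ is the $1/N$ expansion.

\begin{The}\label{main}
There is an absolute constant $c_0>0$, and for every closed family there
is a finite renormalization, such that all the correlation functions
\eqref{corr} of the resulting operators have the following properties.
\begin{enumerate}
\item For every $N\geq2$, the Borel transform $\hat G$ converges near $0$.
It continues analytically along every path of length less than $c_0N$
that starts at $0$ and does not meet $\Z$ again.
\item For every $h\geq0$, the same holds for the Borel transform of
$G^{(h)}$, with no restriction on the length.
\end{enumerate}
\end{The}

In particular $\limsup_m(|G_m|/m!)^{1/m}\leq1$ as soon as $N\geq1/c_0$.

For an operator that renormalizes multiplicatively, the finite
renormalization drops out of ratios. Consider for instance $\tr F^2$. By
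\cite{JL} it belongs to a closed family whose other members do not
contribute to its correlation functions at distinct points. The proof
below then gives the conclusions of the theorem for the gauge invariant
series
\[
\langle\tr F^2(y)\,\tr F^2(0)\rangle\,/\,
\langle\tr F^2(y')\,\tr F^2(0)\rangle .
\]

We prove both parts together. For (1) we put $\nu=N^{-2}$. For (2) we take
coefficients in $\C[\nu]/(\nu^{h+1})$. We refer to this second case as
$N=\infty$, and there we allow constants to depend on $h$.

\section{Wilsonian form of the renormalization group}

Let $\bE_C$ denote the Gaussian average over a field $\psi$ of covariance
$C/x$, understood as a sum of graphs, and let $H=e^{-p^2/4}$. The
\emph{effective interaction} and the \emph{effective insertion} of a
product $\cO$ of operators are
\[
V(\phi)=\frac1x\log\bE_{C_1}e^{xI(H\phi+\psi)},\qquad
O(\phi)=\frac{\bE_{C_1}\big(\cO(H\phi+\psi)\,e^{xI(H\phi+\psi)}\big)}
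{\bE_{C_1}e^{xI(H\phi+\psi)}},
\]
taken at $D=4$. Terms independent of $\phi$ are always omitted from the
logarithm. Both are formal series in $1/x$ and in the degree in $\phi$.

For a finite set of points, let $\tau$ be the least length of a connected
union of segments containing it.

\begin{Lem}\label{decay}
Fix an order in $1/x$ and a degree. The kernels of $V$, and of the
connected parts of $O$, are bounded by $Ce^{-\epsilon\tau^2}$ for some
$C,\epsilon>0$. Here $\tau$ refers to the arguments of the kernel together
with the insertion points. The bound is uniform as long as the insertion
points stay at mutual distance at least $\delta>0$.
\end{Lem}

\begin{proof}
It suffices to bound the Laurent coefficients at $D=4$ of one connected
graph. Regard each factor $H$ as a line of parameter $1/4$ ending at a
fixed point. After integration over the internal vertices, the integrand
is a prefactor, polynomial in the differences of the fixed points, times
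$e^{-q/4}$. Here $q$ is the minimum of $\sum_e|y_e|^2/\alpha_e$ over the
positions of the internal vertices, $y_e$ being the vector along the line
$e$. Since $\alpha_e\leq1$, one has $q\geq\epsilon\tau^2$.

In a Hepp sector $\alpha_1\leq\dots\leq\alpha_k\leq\alpha_{k+1}=1$ use the
variables $t_i=\alpha_i/\alpha_{i+1}$. As usual \cite{BM}, the prefactor
is a product of powers of the $t_i$, with exponents affine in $D$, and of
a function smooth on the closed cube. The continuation in $D$ involves
finitely many derivatives in the $t_i$.

If there is at most one insertion, $q$ is smooth on the cube. Otherwise
let $j$ be the first index such that the lines $1,\dots,j$ join two
insertion points. Then $\alpha_jq$ is smooth on the cube, and
$q\geq\epsilon\delta^2/\alpha_j$. In both cases $e^{-q/4}$ is smooth on
the cube, and each of its derivatives is $O(e^{-\epsilon'\tau^2})$.
\end{proof}

We now define one step of Wilson's transformation. It depends on a ratio
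$L>1$, a pair $\zeta=(\zeta_A,\zeta_c)$ and a scalar $r$, both close to $1$.
Put
\begin{align*}
B(p)&=\big(1+(\zeta-1)(1-\chi(p^2))\Pi\big)^{-1},\\
Q(p)&=-(\zeta-1)\,e^{-p^2/2}KB(p),\\
J(p)&=r\,\zeta^{1/2}\,e^{-(1-L^{-2})p^2/4}B(p),\\
\Gamma(p)&=e^{p^2/2}\Big(\chi(p^2)-
\frac{\chi(L^2p^2)}{\zeta-(\zeta-1)\chi(L^2p^2)}\Big)\frac K{p^4}.
\end{align*}
With $S\phi(y)=L^{-1}(J\phi)(y/L)$, we set
\begin{equation}\label{step}
\begin{aligned}
\cR(V)(\phi)&=\tfrac12\langle\phi,Q\phi\rangle
+\frac1{r^2x}\log\bE_\Gamma\,e^{xV(S\phi+\psi)},\\
(\cT O)(\phi)&=\frac{\bE_\Gamma\big(O(S\phi+\psi)\,e^{xV(S\phi+\psi)}\big)}
{\bE_\Gamma\,e^{xV(S\phi+\psi)}}.
\end{aligned}
\end{equation}

\begin{Lem}\label{change}
Substitute $\Phi(y)=r\zeta^{1/2}L^{-1}\Phi'(y/L)$ in the action and in the
insertion. Write the new action in the form \eqref{action}, with $r^2x$ in
place of $x$. Then the new effective interaction and insertion are
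$\cR(V)$ and $\cT O$.
\end{Lem}

\begin{proof}
First substitute only $\Phi=\zeta^{1/2}\Phi'$, and use the cutoff $T=L^2$.
The new interaction is
$I(\zeta^{1/2}\Phi')-\frac12\langle\Phi',(\zeta-1)K\Phi'\rangle$. Sum the
chains of the quadratic vertex, in a background field $\phi'$. This
produces a quadratic term with symbol $-(\zeta-1)KB(Lp)$. The argument of
$I$ becomes $\zeta^{1/2}B(Lp)\phi'$ plus a Gaussian field, whose
covariance is $1/x$ times
\[
\zeta B(Lp)\,C_{L^2}=C_1+H^2\Gamma .
\]
Averaging over the part $C_1$ gives $V\circ H^{-1}$ and $O\circ H^{-1}$. By
(A), the remaining average can be taken in four dimensions. Finally put
$\phi'(y)=rL^{-1}(H\phi)(y/L)$, which brings the cutoff back to $1$.
\end{proof}

Let $e_A,e_c$ be the two terms of $\frac12\langle\phi,H^2K\phi\rangle$. We
choose linear forms $\kappa=(\kappa_A,\kappa_c)$ dual to them. We require
that $\kappa(V)$ depend only on the second derivatives at $p=0$ of
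$e^{p^2/2}$ times the symbol of the quadratic part of $V$. One has
$\kappa(V)=1-z$ up to graphs with loops, which carry a factor $1/x$. Thus
there is a unique $z$ such that
\begin{equation}\label{normV}
\kappa(V)=0 .
\end{equation}
We fix this $z$. It does not depend on $L$.

Let $t_0=\log L^2$, and let $\sigma(x)=x-t_0+O(1/x)$ be the flow
\eqref{flow} at time $-t_0$. This series converges for large $x$. For a
closed family, let $O(x;y)$ be the row vector of its effective insertions
at $y$. For several families, let $O(x;y_1,\dots,y_n)$ be the effective
insertion of the product.

\begin{Pro}\label{traj}
Put $r=(\sigma(x)/x)^{1/2}$. There is a pair of series $\zeta=1+O(1/x)$
such that
\begin{equation}\label{eqV}
V\circ\sigma=\cR(V).
\end{equation}
For each closed family there is a matrix $\Xi=1+O(1/x)$ such that
\begin{equation}\label{eqO}
O(\sigma(x);y_1,\dots,y_n)\;\Xi_1\otimes\cdots\otimes\Xi_n
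=L^{\Delta_1+\dots+\Delta_n}\,\cT O(x;Ly_1,\dots,Ly_n).
\end{equation}
\end{Pro}

\begin{proof}
The dilation in Lemma \ref{change} replaces $\mu$ by $L\mu$, and the factor
$\zeta^{1/2}$ replaces $z$ by $z\zeta$. By (B) we can restore $\mu$. This
replaces $x$ by $\sigma(x)=r^2x$ and multiplies $z\zeta$ by a pair of
series $z_1=1+O(1/x)$. Choose $\zeta$ so that $z_1z\zeta=z\circ\sigma$. The
new action is then the original one evaluated at $\sigma(x)$, which gives
\eqref{eqV}. Under the same operations, a closed family at $Ly$ becomes
$L^{-\Delta}$ times the same family at $y$, up to a matrix $1+O(1/x)$. This
gives \eqref{eqO}.
\end{proof}

At this stage nothing is known about the growth of the coefficients of
$\zeta$ and $\Xi$. We shall treat them as unknowns.

\section{Estimates uniform in the number of colors}

A translation invariant functional $V_k$ of degree $k$ is $N^2$ times a
finite sum of terms
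\[
\int v(w_1,\dots,w_k)\;
\big(\text{product of traces of }\phi_{i_1}(w_1),\dots,\phi_{i_k}(w_k)\big)
\;dw_1\cdots dw_k ,
\]
where the $i_j$ label the components of the field. We define $\|V_k\|$ as
the infimum, over such expressions, of
$\sum\int|v|\,e^{\tau}dw_2\cdots dw_k$ with $w_1=0$. Let $\cV_\rho$ be the
Banach space of the sums $V=\sum_{k\geq2}V_k$ with
\[
\|V\|_\rho=\sum_k\rho^k\|V_k\|<\infty .
\]

For a finite set $Y\subset\R^4$ we define the space $\cW_{Y,\rho}$ of
functionals localized near $Y$ in the same way, with the following changes.
All degrees $k\geq0$ occur, there is no factor $N^2$, and all the $w_j$ are
integrated in the norm. The traces may contain the matrices $\theta$ of the
operators considered. Finally $\tau$ is replaced by the least length of a
union of segments joining each $w_j$ to some point of $Y$. A product of
functionals localized near $y_1,\dots,y_n$ is localized near
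$\{y_1,\dots,y_n\}$, and its norm is at most the product of the norms.

Expanding \eqref{step} by the number of loops, with $V$ and $O$ regarded as
vertices, we write $\cR=\sum_\ell x^{-\ell}\cR_\ell$ and
$\cT=\sum_\ell x^{-\ell}\cT_\ell$.

\begin{Pro}\label{bound}
There is an absolute constant $L_0\geq2$ with the following property. For
$L$ in a compact subset of $[L_0,\infty)$ there are $\delta,C>0$,
independent of $N$, $\rho$ and $Y$, such that $\cR_\ell$ and
$\cT_\ell:\cW_{LY,\rho}\to\cW_{Y,2\rho}$ are holomorphic functions of
$(r,\zeta,V)$ in the domain
\[
|r-1|<\delta,\qquad|\zeta-1|<\delta,\qquad\|V\|_\rho<\delta\rho^2,
\]
and satisfy there
\begin{equation}\label{gevrey}
\rho^{-2}\|\cR_\ell\|_{2\rho}+\|\cT_\ell\|
\leq C^{\ell+1}\rho^{-2\ell}\,(1+\ell/N)^\ell .
\end{equation}
Suppose moreover that $O_1,\dots,O_n$ are localized near points at mutual
distance at least $d$. Then the $\ell$-loop part of
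$\cT(O_1\cdots O_n)-\prod_i\cT O_i$ is bounded in norm by
$e^{-d/2}\prod_i\|O_i\|_\rho$ times the right side of \eqref{gevrey}.
\end{Pro}

\begin{proof}
Recall that $1-\chi(s)=O(s^2)$. For $\zeta$ close to $1$, it follows that
the symbols $Q$, $J$ and $\Gamma$ are holomorphic in the tube
$|\mathrm{Im}\,p|\leq2$, with Gaussian decay. Their kernels are therefore
$O(e^{-2|y|})$. In particular the quadratic term of $\cR$ has norm
$O(\rho^2)$. Let $\gamma$ bound both the integral and the supremum of
$|\Gamma(y)|e^{|y|}$.

For $r=\zeta=1$, the kernel of $J$ is a heat kernel at a time at most $1/4$.
Hence, for small $\delta$, the integral of $|J(y)|e^{|y|}$ is bounded by an
absolute constant $M\geq1$. Composition with $S$ multiplies the norm in
degree $k$ by at most $L^4(M/L)^k$. For this estimate one only needs the
weight $e^{\tau/L}$ on the original kernel. With $L_0=32M$, it is enough to
bound the sums of graphs, before composition with $S$, in the norm of radius
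$\rho_1=\rho/16$.

Consider the connected graphs with $\ell$ loops on $m$ labelled vertices of
degrees $k_1,\dots,k_m$. They carry a factor $1/m!$. We overcount them by
choosing a spanning tree, then $2\ell$ of the remaining legs, then a pairing
of these legs. For $m\geq2$, Cayley's formula bounds the number of trees,
with the choice of the legs they use, by
\[
(m-2)!\prod_i\sum_{j\geq1}\frac{k_i!}{(k_i-j)!\,(j-1)!}
\leq(m-2)!\prod_i4^{k_i}.
\]
The choice of the $2\ell$ legs costs at most $\prod_i2^{k_i}$.

Let $\Lambda$ be the sum of the lengths of all the lines and of the lengths
$\tau$ attached to the vertices. It bounds the length $\tau$ of the external
points. We estimate the lines of the tree by their integrals, and the other
lines by their suprema. Then the integral of the graph against $e^\Lambda$
is at most $\gamma^{m-1+\ell}\prod_i\|V_{k_i}\|$.

It remains to sum the color factors. By \eqref{color}, each line of the tree
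gives two terms with coefficients $\pm1$, since its factor $\nu$ cancels the
factor $N^2$ of a vertex. We are left with a product of traces, in which
$2\ell$ fields have to be paired. Each pairing gives terms of the form
$\pm\nu^j$ times a product of traces.

To add the absolute values of these coefficients, change the minus signs in
\eqref{color} to plus signs and replace all the other matrices by the
identity. The sum becomes the expectation of $\prod_i\tr X^{p_i}$, with
$\sum p_i=2\ell$. Here $X$ is the Hermitian Gaussian matrix with covariance
$N^{-1}\delta_{il}\delta_{jk}+N^{-2}\delta_{ij}\delta_{kl}$ between $X_{ij}$
and $X_{kl}$. This expectation is at most that of $\|X\|^{2\ell}$. The
operator norm $\|X\|$ has bounded mean, and it is an $O(N^{-1/2})$-Lipschitz
function of standard Gaussian variables. Gaussian concentration thus bounds
the sum by $C^\ell(1+\ell/N)^\ell$. Evaluating at $N=\ell$ shows that the
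coefficients of $1,\nu,\dots,\nu^h$ add up to at most $\ell^{2h}(2C)^\ell$.
This covers the case $N=\infty$.

The graph has $\sum k_i-2(m-1+\ell)$ external legs. The total is therefore at
most
\[
\big(C\gamma\rho_1^{-2}(1+\ell/N)\big)^\ell
\sum_{m\geq1}(2\gamma\rho_1^{-2})^{m-1}\|V\|_{8\rho_1}^m ,
\]
which gives the bound on $\cR_\ell$ for small $\delta$. The same count, with
one distinguished vertex $O$, gives the bound on $\cT_\ell$.

For the last assertion, regard $O_1\cdots O_n$ as a single vertex, weighted by
the product of the weights of its factors. The difference consists of the
graphs that connect two of the factors. For these one has $\Lambda\geq d$, so
that $e^{\Lambda/L}\leq e^{-d/2}e^{\Lambda}$.
\end{proof}

\section{The classical fixed point}

From now on $L\in[L_0,2L_0]$. Let $V_*$ be the term of order $x^0$ in $V$. It
is the sum of the tree graphs of the classical action. It starts in degree
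three, and it depends neither on $N$ nor on $L$. By \eqref{eqV}, it is a formal
fixed point of $\cR_0$ at $r=\zeta=1$.

\begin{Lem}
There is an absolute constant $\rho>0$ such that
$\|V_*\|_\rho\leq\delta\rho^2/2$.
\end{Lem}

\begin{proof}
Let $V_*^{\leq k}$ be the part of degree at most $k$. By Lemma \ref{decay},
the function $f(\rho)=\rho^{-2}\|V_*^{\leq k}\|_\rho$ is continuous, and it
tends to $0$ with $\rho$. The functionals $V_*^{\leq k}$ and
$\cR_0(V_*^{\leq k})$ agree up to degree $k$. So whenever $f(\rho)<\delta$,
the bound \eqref{gevrey} gives
\[
f(\rho)\leq\rho^{-2}\|V_*^{\leq k_0}\|_\rho+C\,2^{-k_0}
\]
for any $k_0$. Choose $k_0$, and then $\rho_0$, so that the right side is at
most $\delta/2$ for $\rho\leq\rho_0$. By continuity $f(\rho_0)\leq\delta/2$,
for every $k$.
\end{proof}

We fix this $\rho$. The action is invariant under $\phi(y)\mapsto-\phi(-y)$,
and this involution commutes with our constructions. Let $\cV$ be the even
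part of $\cV_\rho$. Write $\cW_Y=\cW_{Y,\rho}$, and decompose
$\cW=\cW_{\{0\}}$ into its even and odd parts $\cW^\pm$. Let $\cL_*$ be the
derivative of $\cR_0$ with respect to $V$, and let $\cT_*$ be the value of
$\cT_0$, both taken at $r=\zeta=1$ and $V=V_*$.

These two operators do not lower the degree. By \eqref{gevrey}, their norm on
functionals of degree greater than $k$ is $O(2^{-k})$. We shall use the
following consequence, which also holds for $\cT_*$.
\begin{itemize}
\item[($*$)] Let $\xi\neq0$, and let $U$ be a formal sum of homogeneous
functionals of finite norm. If $(\xi-\cL_*)U$ has finite norm, then so does
$U$.
\end{itemize}
Indeed, in degrees greater than a large $k$, the operator $\xi-\cL_*$ is
invertible both on the Banach space and on formal sums.

Apply ($*$) order by order to \eqref{eqV}, and to \eqref{eqO} with $n=1$. It
shows that the coefficients of $V(x)$ lie in $\cV$ and those of $O(x;0)$ lie
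in $\cW$.

\begin{Pro}\label{spec}
The spectrum of $\cL_*$ on $\cV$ is contained in $\{0\}\cup L^{2\Z}$. That of
$\cT_*$ on $\cW^\pm$ is contained in
$\{0\}\cup\{L^{-n}:n\geq0,\ (-1)^n=\pm1\}$, and the eigenspace for $1$
consists of the constant functionals. In both cases the resolvent has only
simple poles away from $0$.
\end{Pro}

\begin{proof}
We treat $\cL_*$. The argument for $\cT_*$ is the same, without the factor
$L^4$. By triangularity and the bound $O(2^{-k})$, the nonzero spectrum and
its algebraic multiplicities are those of the diagonal blocks
$U\mapsto U\circ S$.

In degree $k$, write the symbol of $U$ as $f(p)\prod_ie^{-p_i^2/4}$. The block
acts by $f(p)\mapsto L^{4-k}f(p/L)$. On the finite dimensional space of Taylor
coefficients of $f$ of order less than $j_0$, it is diagonal, with eigenvalue
$L^{4-k-j}$ in order $j$. By parity, $k+j$ is even.

Suppose that these Taylor coefficients vanish, so that the moments of order
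less than $j_0$ of the kernel of $U$ vanish. The $n$-th power of the block
shrinks the kernel by $L^n$, and convolves it with heat kernels at a time
between $1/8$ and $1/4$. Taylor's formula for these heat kernels bounds the
norm of the result by $C_{k,j_0}L^{n(4-k-j_0)}\|U\|$. Since $j_0$ is
arbitrary, we have found the nonzero spectrum. Moreover the algebraic
multiplicity of $L^{4-\Delta}$ is the number of independent integrated
monomials of dimension $\Delta$.

Now insert such a monomial once in the tree graphs of the classical action. The
algebraic identity of Lemma \ref{change}, at tree level, shows that the result
is a formal eigenvector with eigenvalue $L^{4-\Delta}$. It has finite norm by
($*$). Its term of lowest degree is the monomial composed with $H$, so these
eigenvectors are independent. Hence the geometric and algebraic multiplicities
agree.
\end{proof}

\section{Difference equations in the Borel plane}

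This section does not use the preceding ones. Let $\Omega$ be a nonzero
discrete subgroup of $\C$, let $\eta(u)$ be the distance from $u$ to $\Omega$,
and let $R>0$.

\begin{Def}
For a Banach space $E$, we denote by $\cA_R(E)$ the space of the series
$f\in E[[1/x]]$ such that $\hat f$ converges near $0$ and continues along every
path of length less than $R$ that starts at $0$ and does not meet $\Omega$
again.
\end{Def}

We describe $\cA_R(E)$ by norms for which a product can be estimated without
enlarging the domain. Choose $d,R_1>0$ and $0<s_0\leq1$, with $R_1+s_0<R$ and
with $2s_0$ smaller than the modulus of every nonzero element of $\Omega$. Call
a Lipschitz path $\gamma:[0,1]\to\C\smallsetminus\Omega$ \emph{admissible} if
\[
0<|\gamma(0)|<s_0,\qquad \operatorname{ess\,sup}|\gamma'|<R_1,\qquad
\operatorname{ess\,sup}\,|\gamma'|/\eta(\gamma)<d .
\]
If $s=|\gamma(0)|$, then along such a path
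\begin{equation}\label{size}
\eta(u)\geq e^{-d}s,\qquad|u|\leq\min(e^ds,R).
\end{equation}

Suppose that $\hat f$ is holomorphic for $|u|<s_0$ and continues along all
admissible paths. Let $f^\sharp(s)$ be the supremum of $\|\hat f\|$ at the ends
of the admissible paths with $|\gamma(0)|=s$. The series with $f^\sharp$
bounded form a Banach space, because the ends of the admissible paths fill an
open subset of the universal cover of $\C\smallsetminus\Omega$.

The intersection of these spaces, over all choices of $d,R_1,s_0$, is
$\cA_R(E)$. Indeed, a path of length less than $R$ is admissible for some
choice, once one removes a short initial piece and parametrizes the rest at
constant speed. Conversely, $f^\sharp$ is bounded for $f\in\cA_R(E)$ by Ascoli's
theorem.

The deformation in the next proof is Sauzin's \cite{Sau1}. The point for us is
that it preserves admissibility.

\begin{Lem}\label{conv}
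For series $f,g$ without constant term, multiplied by a bilinear map of norm at
most one,
\[
(fg)^\sharp(s)\leq e^d\int_0^sf^\sharp(s')\,g^\sharp(s-s')\,ds' .
\]
\end{Lem}

\begin{proof}
The Borel transform of $fg$ is $\int_0^u\hat f(v)\hat g(u-v)\,dv$. Given an
admissible $\gamma$ and $\vartheta\in[0,1]$, solve
\[
\frac{\partial v}{\partial t}
=\frac{\eta(v)}{\eta(v)+\eta(\gamma-v)}\,\gamma',\qquad
v(0,\vartheta)=\vartheta\,\gamma(0).
\]
Since $\Omega$ is a group, the denominator is at least $\eta(\gamma)$. Hence
both $v$ and $\gamma-v$ are admissible paths for $0<\vartheta<1$. Also
$v(t,0)=0$ and $v(t,1)=\gamma(t)$. The right side is Lipschitz in $v$ with
constant $|\gamma'|/\eta(\gamma)<d$, so that
$|\partial v/\partial\vartheta|\leq e^d|\gamma(0)|$.

The curves $\vartheta\mapsto v(t,\vartheta)$ thus deform the segment
$[0,\gamma(0)]$ within the domain of the integrand. Near their two ends, the
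factor whose argument is close to $0$ stays on its principal sheet. By Cauchy's
theorem, integration over these curves gives the continuation along $\gamma$.
The estimate follows by taking $t=1$.
\end{proof}

For $\lambda>0$ put $w(s)=\lambda e^{\lambda s}/(1+\lambda s)^2$. This weight
increases with $\lambda$. It satisfies $w*w\leq8w$ and $w\geq\lambda/2$, and
$w(s')\leq2w(s)$ for $s'\leq s$. We set $K_d=8e^d$ and
\[
|f|_n=\sup_{0<s<s_0}\frac{f^\sharp(s)}{s^nw(s)},\qquad
\|f\|=\|f_0\|+K_d\,|f|_0 .
\]
For series without constant term, Lemma \ref{conv} gives
\begin{equation}\label{prod}
|fg|_{m+n}\leq K_d\,|f|_m|g|_n,\qquad
|x^{-1}f|_{n+1}\leq\frac{2e^d}{n+1}\,|f|_n .
\end{equation}
In particular $\|\cdot\|$ is submultiplicative. By \eqref{size},
\begin{equation}\label{small}
|f|_n=O(1/\lambda)\quad\text{for each fixed }f\in\cA_R(E)
\text{ with }f=O(x^{-n-1}).
\end{equation}
Taking $\lambda$ large, one sees that elements of $\cA_R$ without constant term
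can be substituted in any convergent power series.

Let $\sigma(x)=x-t_0+\omega(x)$, where $t_0$ is a nonzero real number and
$\omega=O(1/x)$ is convergent. Translation by $-t_0$ multiplies $\hat f$ by
$e^{t_0u}$, and differentiation multiplies it by $-u$. Taylor's formula
$f\circ\sigma=\sum_j\omega^jf^{(j)}(x-t_0)/j!$ then shows that composition with
$\sigma$ preserves $\cA_R$. By \eqref{size}, \eqref{prod} and \eqref{small} it
also gives
\begin{equation}\label{shift}
|f\circ\sigma-f(x-t_0)|_{n+1}=O(1/\lambda)\,|f|_n .
\end{equation}

We call $F(x,Y)=\sum_{m\geq0}F_m(x)(Y,\dots,Y)$ an \emph{$\cA_R$-germ} if the
$F_m$ are elements of $\cA_R$ with values in the bounded $m$-linear maps, and if
$\|F_m\|$ grows at most geometrically for each of the above norms.

For equations in finite dimension with convergent coefficients, results of the
following kind go back to \'Ecalle \cite{Ec}; see \cite{Kam}. We need to allow
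infinite dimension, divergent coefficients, and a resonance at $u=0$.

\begin{The}\label{diff}
Let $\cM,\cL$ be bounded operators on $E$. Suppose that
$(e^{t_0u}\cM-\cL)^{-1}$ exists for $u\notin\Omega$ and has at most a simple pole
at $u=0$. Let $F$ be an $\cA_R$-germ with $F_0,F_1=O(1/x)$. Then every formal
solution $Y\in x^{-1}E[[1/x]]$ of
\[
\cM(Y\circ\sigma)=\cL Y+F(x,Y)
\]
belongs to $\cA_R(E)$.
\end{The}

\begin{proof}
Fix $d,R_1,s_0$. Let $\cG$ be the operator that multiplies the Borel transform by
$(e^{t_0u}\cM-\cL)^{-1}$. By \eqref{size}, this factor is $O(1/s)$ on the
admissible paths that start at modulus $s$. Therefore
\[
|\cG f|_n\leq C_1|f|_{n+1},
\]
where $C_1$ depends neither on $n$ nor on $\lambda$.

Let $B$ be the coefficient of $1/x$ in $\partial_YF(x,Y(x))$. Let $Y^{[n]}$ be the
sum of the terms of $Y$ up to $x^{-n}$, where $n\geq1$. The remainder
$Z=Y-Y^{[n]}$ solves
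\begin{equation}\label{fix}
Z=\cG f+\cG\big(x^{-1}BZ+\cN(Z)\big),
\end{equation}
where $f=\cL Y^{[n]}+F(x,Y^{[n]})-\cM(Y^{[n]}\circ\sigma)$ lies in $\cA_R(E)$. The
term $\cN(Z)$ is the sum of
\[
\big(\partial_YF(x,Y^{[n]})-x^{-1}B\big)Z,\qquad
-\cM\big(Z\circ\sigma-Z(x-t_0)\big),
\]
and of the terms of order at least two in $Z$ in $F(x,Y^{[n]}+Z)$.

Since the formal remainder is $O(x^{-n-1})$, equation \eqref{fix} shows that
$\cG f=O(x^{-n-1})$. Thus $\cG f$ lies in $\cA_R(E)$, and
$|\cG f|_n=O(1/\lambda)$.

We first choose $n$ so large that $2e^dC_1\|B\|<(n+1)/4$. By \eqref{prod}, the map
$Z\mapsto\cG(x^{-1}BZ)$ then has norm less than $1/4$ for $|\cdot|_n$.

Next we estimate $\cN$ as a map from $|\cdot|_n$ to $|\cdot|_{n+1}$. Its first term
is multiplication by a series $O(x^{-2})$, and has norm $O(1/\lambda)$ by
\eqref{prod} and \eqref{small}. Its second term has norm $O(1/\lambda)$ by
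\eqref{shift}. Since $2n\geq n+1$, the remaining terms have Lipschitz constant
$O(\epsilon)$ on the ball $|Z|_n\leq\epsilon$, uniformly for large $\lambda$. We
choose $\epsilon$ small and then $\lambda$ large. The right side of \eqref{fix} is
now a contraction of this ball, and has a fixed point.

It remains to identify the fixed point with the formal remainder. Suppose that two
solutions of \eqref{fix}, both $O(x^{-n-1})$, differ by $v\,x^{-m-1}+\cdots$ with
$v\neq0$ and $m\geq n$. Their images under $\cN$ differ by $O(x^{-m-3})$. Hence
$(m+1)v=PBv$, where $P$ is the residue at $0$ of $(e^{t_0u}\cM-\cL)^{-1}$. This is
impossible if $n$ was also chosen larger than $\|PB\|$.
\end{proof}

\section{Continuation of the correlation functions}

We return to Yang--Mills theory, with $t_0=\log L^2$ and
\[
\Omega=\Omega_L=\{u:e^{t_0u}\in L^{2\Z}\}=\Z+\frac{2\pi i}{t_0}\,\Z .
\]
With $C$ as in \eqref{gevrey}, we put $c_0=\rho^2/(eC)$ and fix a finite $R<c_0N$.

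For $\ell\geq1$ the Borel transform of $x^{-\ell}$ is entire, and \eqref{size} gives
\[
\|x^{-\ell}\|\leq\frac{2K_d}{\lambda}\,\frac{R^{\ell-1}}{(\ell-1)!}.
\]
It is essential that $K_d$ occurs here only once. As a result the series
\[
\sum_\ell\|x^{-\ell}\|\,(C/\rho^2)^\ell(1+\ell/N)^\ell
\]
converges for every $d$, because the $\ell$-th root of its general term has upper
limit at most $R/(c_0N)<1$. By \eqref{gevrey} and Cauchy's inequalities, $\cR$ and
$\cT$ are therefore $\cA_R$-germs in $(r-1,\zeta-1,V-V_*)$. This is the only place
where the length is restricted. We substitute for $r$ the convergent series
$(\sigma(x)/x)^{1/2}$.

\begin{Pro}\label{resV}
The series $V$ and $\zeta$ belong to $\cA_R$. Consequently so does the operator
valued series $\cT=\cT(x)$ in \eqref{eqO}.
\end{Pro}

\begin{proof}
Put $Y=V-V_*+(\zeta_A-1)e_A+(\zeta_c-1)e_c$. Let $\cM$ be the projection of $\cV$
onto $\ker\kappa$ along $e_A,e_c$. By \eqref{normV} one has $\cM Y=V-V_*$, so that
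\eqref{eqV} has the form required in Theorem \ref{diff}.

We compute its linear part $\cL$. On $\ker\kappa$ it is $\cL_*$, which preserves this
subspace because $\kappa\cL_*=\kappa$. The formula for $Q$ shows that $\cL$ acts as
$-1$ on $e_A$ and $e_c$, modulo $\ker\kappa$. Thus $e^{t_0u}\cM-\cL$ is block
triangular, with diagonal blocks $e^{t_0u}-\cL_*$ and $1$. The hypothesis of Theorem
\ref{diff} follows from Proposition \ref{spec}.
\end{proof}

We can now specify the finite renormalization of a closed family. Let $O=O(x;0)$, and
let $O_*$ be its term of order $x^0$. The entries of $O_*$ are independent, and are
fixed by $L^\Delta\cT_*$. Choose a column $\pi$ of continuous linear forms on $\cW$,
independent of $L$ and $\nu$, such that $\pi O_*=1$. Multiplying the family by
$(\pi O)^{-1}$, we arrange that
\begin{equation}\label{normO}
\pi O=1 .
\end{equation}

\begin{Pro}\label{resO}
With the normalization \eqref{normO}, the series $O(x;y_1,\dots,y_n)$ belongs to
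$\cA_R(\cW)$ for all distinct points $y_1,\dots,y_n$.
\end{Pro}

\begin{proof}
Consider first one insertion at the origin. Applying $\pi$ to \eqref{eqO} gives
$\Xi=L^\Delta\pi\cT O$. Hence
\[
O\circ\sigma=\cT O\,(\pi\cT O)^{-1}.
\]
The entries of $O-O_*$ lie in $\ker\pi$ and have parity $(-1)^\Delta$. The linear part
of the equation is $(1-O_*\pi)L^\Delta\cT_*$. This is the operator induced by
$L^\Delta\cT_*$ on the quotient by the entries of $O_*$. By Proposition \ref{spec} and
Theorem \ref{diff}, $O$ lies in $\cA_R$. So do $\Xi$ and $\Xi^{-1}$.

For several insertions, put $Y_j=\{L^jy_1,\dots,L^jy_n\}$ and
\[
P_j=\prod_iO_i(x;L^jy_i),\qquad X_j=O(x;L^jy_1,\dots,L^jy_n)-P_j .
\]
Write $\Delta=\sum\Delta_i$ and $\Xi=\Xi_1\otimes\cdots\otimes\Xi_n$. By \eqref{eqO},
\begin{equation}\label{eqX}
X_j\circ\sigma=L^\Delta\Big(\cT X_{j+1}+\cT P_{j+1}
-\prod_i\cT O_i(x;L^{j+1}y_i)\Big)\,\Xi^{-1}.
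\end{equation}

Let $E$ be the Banach space of the sequences $(X_j)_{j\geq0}$, with entries in
$\cW_{Y_j}$, normed by $\sup_je^{j^2}\|X_j\|$. The bounds of Proposition \ref{bound}
are uniform in $j$. For the inhomogeneous term of \eqref{eqX} they contain a factor
$e^{-\epsilon L^j}$. Thus \eqref{eqX} is an affine equation in $E$, with coefficients
in $\cA_R$. Its inhomogeneous term and $X$ are both $O(1/x)$, since they consist of
graphs that connect two insertions.

The linear part is $(\cL X)_j=L^\Delta\cT_*X_{j+1}$. It satisfies
$\|\cL^m\|\leq C_2^me^{-m^2}$ for some $C_2$, so its spectrum is $\{0\}$. By Lemma
\ref{decay}, each homogeneous component of each coefficient of $X$ lies in $E$.
Property ($*$) holds for $\cL$, with the same proof, so the coefficients themselves lie
in $E$. Theorem \ref{diff} now gives $X\in\cA_R(E)$.

Finally $O(x;y_1,\dots,y_n)=P_0+X_0$, and the norms of $\cW_{Y_0}$ and $\cW$ are
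equivalent.
\end{proof}

It remains to remove the infrared cutoff.

\begin{Pro}\label{resE}
The limit \eqref{corr} exists and equals $\cE(x)\,O(x;y_1,\dots,y_n)$. Here $\cE$ is a
series in $\cA_R$, with values in the bounded linear maps from $\cW$ to the constant
functionals.
\end{Pro}

\begin{proof}
Put $x_j=\sigma^j(x)$ and $\cT^{(m)}=\cT(x_{m-1})\cdots\cT(x_0)$. Each coefficient of
$\cT(x_j)$, as a series in $1/x$, is a polynomial in $j$. These operators fix the
constants. On the quotient by the constants, their leading term $\cT_*$ has spectral
radius less than one. By induction on the order, each coefficient of $\cT^{(m)}$ tends
to zero exponentially in $m$ on this quotient. The increments $\cT^{(m+1)}-\cT^{(m)}$
are then exponentially small at each order. So $\cT^{(m)}$ converges coefficientwise to
a map $\cE$ with values in the constants.

Write the cutoff as $T=(L^mL')^2$ with $L\leq L'\leq L^2$. After $m$ steps, perform one
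more step of Lemma \ref{change}, with ratio $L'$, with $r=1$, and with
$\prod_{j<m}\zeta(x_j)^{-1}$ in place of $\zeta$. This restores the original
normalization of the kinetic term. Evaluation at $\phi=0$ therefore gives the
correlation function with cutoff $T$. The last step fixes the constants, and its
coefficients grow polynomially in $m$. Hence the limit exists and is $\cE O$. Changing
the last $\zeta$ by a fixed series does not affect the limit. So the limit does not
depend on the choice of $z$ made in splitting the action.

By construction $\cE=(\cE\circ\sigma)\cT$, that is,
\[
\cE\circ\sigma^{-1}=\cE\;(\cT\circ\sigma^{-1}).
\]
The map $\cE$ vanishes on $\cW^-$. Its leading term $\cE_*$ is evaluation at $\phi=0$,
and $\cE_*\cT_*=\cE_*$. On $\cW^+$, the linear part of the equation is composition with
$\cT_*$. By Proposition \ref{spec}, we can apply Theorem \ref{diff} to $\cE-\cE_*$, with
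$-t_0$ in place of $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{resO} and \ref{resE}, $G$ belongs to $\cA_R$ relative to
$\Omega_L$, for every $R<c_0N$ and every $L\in[L_0,2L_0]$. The normalizations
\eqref{normV} and \eqref{normO} do not involve $L$, so $G$ does not depend on $L$. We use
this to remove the non-real points of $\Omega_L$.

Let $\gamma$ be a path as in the theorem, and suppose that the continuation first fails
at $u=\gamma(t)\notin\Z$. Choose $L$ with $u\notin\Omega_L$, and a small disc around $u$
disjoint from $\Omega_L$. Choose $t'<t$ such that $\gamma([t',t])$ lies in this disc.
Perturb $\gamma|_{[0,t']}$, keeping its ends, so that it avoids $\Omega_L$ after its
starting point. A small perturbation does not change the germ obtained at $\gamma(t')$.

If the disc and the perturbation are small enough, the new path followed by any segment
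in the disc has length less than $c_0N$. So the germ extends to the whole disc, which is
a contradiction. This proves (1), and the case $N=\infty$ proves (2).
\end{proof}

\section{The group $U^*$ and the Stokes phenomenon}

We end by relating the result to \cite{CM}. Recall that $U^*=U\rtimes\bG_m$, where $U$ is
the pro-unipotent group whose Lie algebra is free on generators $e_{-n}$ of degree
$n\geq1$. The element $\sum_ne_{-n}$ generates a one parameter subgroup
$\mathbf{rg}:\bG_a\to U$. In the action of $U^*$ defined by the counterterms, $n$ is the
loop number and $\mathbf{rg}$ is the renormalization group.

By Theorem \ref{main}, the series $G^{(h)}$ belong to \'Ecalle's algebra of resurgent
singularities over $\Z$. On this algebra one has the alien derivations $\Delta_n$, for
$n\in\Z\smallsetminus\{0\}$, taken along the directions $0$ and $\pi$. The Stokes
automorphisms of these two directions are $\exp\sum_{n\geq1}q^n\Delta_{\pm n}$, where the
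formal variable $q$ stands for $e^{\mp x}$ (\cite{Ec}, \cite{Sau2}). Let $\cP$ be the
subalgebra generated by all the $G^{(h)}$ and their iterated alien derivatives.

\begin{Pro}
For each sign, the assignment $e_{-n}\mapsto q^n\Delta_{\pm n}$ and the rescalings of $q$
define an action of $U^*(\C)$ by automorphisms of $\cP[[q]]$. In this action
$\mathbf{rg}(1)$ is the Stokes automorphism.
\end{Pro}

\begin{proof}
The operator $q^n\Delta_{\pm n}$ is a derivation of degree $n$ in $q$. Since the Lie algebra
of $U$ is free, there are no relations to check. The exponentials converge in the $q$-adic
topology.
\end{proof}

This proposition is formal once the alien derivations are defined, and it is Theorem
\ref{main} that allows one to define them. The two signs correspond to the infrared and to
the ultraviolet. The degree $n$ now counts powers of $e^{-x}$, that is, of
$\Lambda_{\rm QCD}^2/\mu^2$ up to logarithms.

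The proof shows how the two kinds of possible singularities arise. The negative integers
come from the irrelevant operators, in the equations for $V$ and $O$. The positive integers
come from the expectation values of local operators in the equation for $\cE$, together with
the operators of lower dimension in the equations for $V$ and $O$. It remains open which of
the $\Delta_n$ act nontrivially, and whether the length $c_0N$ can be replaced by $11N/3$.

\end{document}
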